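# The speed of topological transport in the semiclassical regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider waves along a slowly varying interface between two Chern insulators, with any number of bands, and ask how fast topology forces them to move. The answer is a speed of the order of the semiclassical parameter $h$. If the interface has index $\nu$, some waves always cross it within $1/\nu$ times the Heisenberg time, and this constant is optimal.

Our main result describes the dynamics on this time scale for an open class of Hamiltonians, generally non-integrable, which contains generic lattice Chern insulators in steep traps. There, KAM tori forbid classical motion along the interface. Waves nevertheless pass through the tori, in a single direction and at a quantized mean speed.

Finally, we show that the much faster edge states of Dirac operators are unstable: arbitrarily small potentials stop them.

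# A. Introduction

## A.1. Overview

This paper is concerned with the equation
$$(hD_t+H)\Psi_t=0,\qquad h\to0, \tag{A.1}$$
where $H=p^w$ is the Weyl quantization of a Hermitian matrix symbol $p(x,\xi)$. We allow two settings:

- *Lattice models:* $p\in C_b^\infty(\mathbb R^2\times\mathbb T^2)$ with $\mathbb T^2=\mathbb R^2/2\pi\mathbb Z^2$, and $H$ acts on $\ell^2(h\mathbb Z^2,\mathbb C^N)$.
- *Dirac models:* $p-\xi_1\sigma_1-\xi_2\sigma_2\in C_b^\infty(\mathbb R^4)$, and $H$ acts on $L^2(\mathbb R^2,\mathbb C^2)$.

The bulk-edge correspondence assigns a net conductance $\nu$ to an interface across which the Chern number jumps by $\nu$. Being an identity between traces, it does not describe the motion of any given wave. Drouot [D22], following [BB+23], proposed a dynamical version. For traceless $2\times2$ symbols, he showed that the curve of conical crossings guides wavepackets in one direction, at a speed of order one. This leaves open what happens for general symbols, and which part of the phenomenon is due to topology.

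We answer in terms of the Heisenberg time. If a portion of the interface has phase space volume $\mathcal V$ per unit energy, this time is $2\pi h$ times its density of states:
$$t_H=\frac{\mathcal V}{2\pi h}.$$
It lies far beyond the Ehrenfest time, of order $|\log h|$, to which the general theory of semiclassical propagation is limited. We prove three things.

- For an open class of symbols, *every* wavepacket in a given band and energy range is unable to move backwards. On average these wavepackets go around the sample $\nu$ times per Heisenberg time, although the classical trajectories are trapped (Theorems A.1 and A.2).
- For an arbitrary symbol, some waves cross a given portion of the interface as soon as the time exceeds $t_H/\nu$. The constant is optimal (Theorem A.3).
- Topology does not protect the speed of the edge states of [D22]. Arbitrarily small potentials, which leave $\nu$ unchanged, block them for all bounded times (Theorem A.4).

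## A.2. An example

Consider a crystal in a confining potential:
$$p(x,\xi)=p_0(\xi)+RV(x),\qquad (x,\xi)\in\mathbb R^2\times\mathbb T^2.$$
The steepness $R$ will be large but independent of $h$. The edge is a closed curve $\Gamma\subset V^{-1}(0)$, near which $V$ is real-analytic and $\nabla V\ne0$. It need not be convex.

Let $e(\xi)$ be an eigenvalue of $p_0(\xi)$ that is simple for all $\xi$. For generic $p_0$, every eigenvalue has this property. Its eigenprojector $P(\xi)$ has Chern number
$$\nu=\frac1{2\pi i}\int_{\mathbb T^2}\operatorname{tr}\big(P[\partial_1P,\partial_2P]\big)\,d\xi .$$
Set $\lambda=e(\xi)+RV(x)$. At a fixed Fermi energy this band is filled on one side of $\Gamma$ and empty on the other. Given a compact interval $J$, the states of the interface occupy the shell
$$\mathcal U_J=\{(x,\xi):\ x\text{ near }\Gamma,\ \lambda(x,\xi)\in J\}.$$

**Definition A.1.** For $z=(x_0,\xi_0)$, let $u(z)$ be a unit eigenvector of $p(z)$ for $\lambda(z)$. The wavepacket at $z$ is
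$$\psi_z=g_z\,u(z),\qquad g_z(x)=c_h\,e^{\frac ih\xi_0\cdot x-\frac{|x-x_0|^2}{2h}}.$$
Here $c_h=(h/\pi)^{1/2}$ on the lattice and $c_h=(\pi h)^{-1/2}$ on $\mathbb R^2$, so that $\|\psi_z\|=1+O(h^\infty)$.

Let $x_s$ be the solution, starting at $x_0$, of
$$\frac{dx_s}{ds}=\frac{\nu}{2\pi}\nabla V(x_s)^\perp,\qquad \nabla V^\perp=(-\partial_2V,\partial_1V). \tag{A.2}$$

**Theorem A.1.** *Fix $J$, $s>0$ and $\varepsilon>0$, and let $R$ be large enough. Let $\Psi_t$ solve (A.1) with $\Psi_0=\psi_z$, and set $t=s/(Rh)$.*

*(i) Along every Hamiltonian trajectory of $\lambda$ in $\mathcal U_J$, the position stays forever within $\varepsilon$ of its initial value.*

*(ii) For every $z\in\mathcal U_J$, the mass of $\Psi_t$ outside the $\varepsilon$-neighborhood of the arc $\{x_\sigma:0\le\sigma\le s\}$ tends to $0$ with $h$.*

*(iii) For small $h$, and for all $z\in\mathcal U_J$ outside a subset of relative volume $\varepsilon$,*
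$$\sum_{|x-x_s|>\varepsilon}|\Psi_t(x)|^2\le\varepsilon .$$

*These conclusions survive all sufficiently small $C_b^\infty$ perturbations of $p$.*

So when $\nu\neq0$, the classical particle stays in place while the wave travels around the sample, as many times as we like, and remains localized. Its speed depends on the crystal only through the Chern number.

## A.3. General result

### A.3.1. Assumptions and definitions

We write $X_a=\partial_\xi a\cdot\partial_x-\partial_xa\cdot\partial_\xi$, $\{a,b\}=X_ab$ and $\mathbb S=\mathbb R/\mathbb Z$. Let $\lambda$ be a simple eigenvalue of $p$ on an open subset $\mathcal U$ of phase space, with eigenprojector $P$. We assume:

- $(\mathcal A_1)$ There are an open interval $I$ and a smooth map $y:\mathcal U\to\mathbb S$ such that $(\lambda,y):\mathcal U\to I\times\mathbb S$ is a fibration by two-dimensional tori $\mathcal T_{E,y}$.
- $(\mathcal A_2)$ There is a compact set $\mathcal C\subset\mathbb S$, of positive measure and without isolated points, such that for $E\in I$ and $y\in\mathcal C$ the flow of $X_\lambda$ preserves $\mathcal T_{E,y}$ and is uniquely ergodic on it.

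The variable $y$ is the position along a closed interface, and the tori are its cross-sections. Assumption $(\mathcal A_2)$ is what KAM theory provides. We assume nothing about the flow in the gaps $y\notin\mathcal C$, where it may be chaotic.

Define the area form $\ell$ on the tori, which also orients them, and the Berry curvature $\Omega$ by
$$d\lambda\wedge dy\wedge\ell=dx_1\wedge dx_2\wedge d\xi_1\wedge d\xi_2,\qquad \Omega(X,Y)=\frac1i\operatorname{tr}\big(P[XP,YP]\big).$$
We set
$$\rho(E,y)=\int_{\mathcal T_{E,y}}\ell,\qquad \nu=\frac1{2\pi}\int_{\mathcal T_{E,y}}\Omega\ \in\mathbb Z.$$
The Chern number $\nu$ does not depend on $(E,y)$. The volume of the energy surface, the proportion of it filled by the tori of $(\mathcal A_2)$, and the expected rate of rotation are
$$\mathcal V(E)=\int_{\mathbb S}\rho\,dy,\qquad \gamma(E)=\frac1{\mathcal V}\int_{\mathcal C}\rho\,dy,\qquad \alpha(E)=\frac{2\pi\nu}{\mathcal V(E)}.$$
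We measure progress along the interface by the proportion of invariant tori left behind:
$$\theta(E,y)=\frac1{\gamma\mathcal V}\int_0^y\mathbf 1_{\mathcal C}\,\rho\,dy'\ \in\mathbb S .$$
Functions of $(E,y)$ are regarded as functions on $\mathcal U$. Note that $\theta$ is continuous and is conserved by the classical flow.

Finally, let $\mathcal U_J=\mathcal U\cap\{\lambda\in J\}$ for compact intervals $J\subset I$. The propagator and the transition probability at time $t=\tau/h$ are
$$U_\tau=e^{-i\tau H/h^2},\qquad \mu_\tau(z,z')=\frac{|\langle\psi_{z'},U_\tau\psi_z\rangle|^2}{(2\pi h)^2},\qquad z,z'\in\mathcal U.$$
The integral of $\mu_\tau(z,\cdot)$ is at most $1+O(h^\infty)$.

### A.3.2. Main result

**Theorem A.2.** *Assume $(\mathcal A_1)$ and $(\mathcal A_2)$, and fix $\tau\in\mathbb R$. Below, $\alpha$ and $\gamma$ are evaluated at $\lambda(z)$, and $h\to0$.*

*(i) For every $z\in\mathcal U$, the integral of $\mu_\tau(z,\cdot)$ over any neighborhood of*
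$$\Big\{z'\in\mathcal U:\ \lambda(z')=\lambda(z),\quad \theta(z')\in\theta(z)+\frac{\alpha\tau}{\gamma}\,[0,1]\Big\}$$
*tends to $1$.*

*(ii) Suppose that $|\alpha\tau|<\gamma$ on $J$, so that this arc does not close up. Let the displacement $\Delta(z,z')\in\mathbb R$ be the representative of $\theta(z')-\theta(z)$ nearest to $\alpha\tau/(2\gamma)$. Then*
$$\int_{\mathcal U_J}\int_{\mathcal U}\Delta(z,z')\,\mu_\tau(z,z')\,dz'dz\ \longrightarrow\ \int_{\mathcal U_J}\alpha\tau\,dz=2\pi\nu\tau|J|.$$

*(iii) For every $\tau$,*
$$\limsup_{h\to0}\int_{\mathcal U_J}\int_{\mathcal U}\operatorname{dist}\big(\theta(z'),\theta(z)+\alpha\tau\big)^2\mu_\tau(z,z')\,dz'dz\le\frac{\pi^2}4\int_{\mathcal U_J}(\alpha\tau)^2\,\frac{1-\gamma}{\gamma}\,dz .$$

Note that $\alpha\tau=\nu t/t_H$. Part (i) says that the invariant tori are barriers when $\nu=0$ and can be crossed in only one direction otherwise. Part (ii) says that the mean speed is exactly $\nu$ turns per Heisenberg time, however small the proportion of tori. Part (iii) says that most wavepackets travel at this speed when the gaps are small. We do not describe what a wave does inside a gap, and we do not expect the left side of (iii) to vanish in general.

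The theorem has a stationary counterpart.

**Corollary A.1.** *Assume in addition that $\nu\ne0$. Let $a\in L^2(\mathcal U_J)$ vanish for $y\notin\mathcal C$ and have zero Liouville mean on almost every energy surface. For any orthonormal families $(\phi_j)$ of eigenfunctions of $H$,*
$$h^2\sum_j\Big|\int a(z)\,\frac{|\langle\psi_z,\phi_j\rangle|^2}{(2\pi h)^2}\,dz\Big|^2\longrightarrow0 .$$

The shell $\mathcal U_J$ carries on the order of $h^{-2}$ states. Hence almost all eigenfunctions see the whole Cantor family of tori as one ergodic component. This is the opposite of the usual picture of quantized KAM systems, where states are attached to individual tori.

## A.4. Arbitrary interfaces and conical crossings

We now drop all assumptions on multiplicities and on the classical flow. Let $(x_1,x_2)$ be orthonormal coordinates, not necessarily aligned with the lattice. Suppose that $p$ has no eigenvalue in an open interval $I$ when $|x_2|$ is large. We say that the interface has *index* $\nu$ if, for small $h$,
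$$2\pi\operatorname{Tr}\big(\chi(H)\,i[H,\Lambda(x_1)]\big)=\nu\int\chi \tag{A.3}$$
whenever $\chi\in C_c^\infty(I)$ and $\Lambda$ is a smooth step from $0$ to $1$. The bulk-edge correspondence [EG02, B19, QB24] identifies $\nu$ with the difference of the bulk Chern numbers. We only use (A.3).

**Theorem A.3.** *Suppose that the interface has index $\nu>0$. For $a<b$ and a compact interval $J\subset I$, let*
$$\mathcal V=\frac1{|J|}\int_{a<x_1<b}\operatorname{tr}\mathbf 1_J(p)\,dx\,d\xi .$$
*If $\tau>\mathcal V/(2\pi\nu)$, there are normalized solutions of (A.1), with spectrum in $J$, such that*
$$\|\mathbf 1_{x_1>a}\Psi_0\|\to0,\qquad \|\mathbf 1_{x_1\le b}\Psi_{\tau/h}\|\to0 .$$
*There are symbols for which this fails for every $0\le\tau<\mathcal V/(2\pi\nu)$.*

Our last result concerns the basic model of [BB+23, D22], with an added potential:
$$p=\xi_1\sigma_1+\xi_2\sigma_2+m(x)\sigma_3+V(x). \tag{A.4}$$
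Assume that $\Gamma=m^{-1}(0)$ is homeomorphic to $\mathbb R$ and that $\nabla m\neq0$ on $\Gamma$. When $V=0$, the edge state runs along $\Gamma$ at unit speed.

Fix a closed disk $D$ centered on $\Gamma$. Let $\Gamma_-$ and $\Gamma_+$ be the unbounded components of $\Gamma\setminus D$, upstream and downstream. Let $\mathcal O$ be the set of real $V\in C^\infty$, supported in $D$ and small enough in $C^1$, whose restriction to $\Gamma$ has two consecutive simple zeros. This set is open and contains arbitrarily small potentials.

**Theorem A.4.** *For $V$ in a residual subset of $\mathcal O$, the following holds. Let $x_0\in\Gamma_-$, $A\in\mathcal S(\mathbb R^2,\mathbb C^2)$ and $\Psi_0(x)=h^{-1/2}A\big((x-x_0)/\sqrt h\big)$. Then for every $t$, every weak limit of $|\Psi_t|^2dx$ as $h\to0$ gives zero mass to $\Gamma_+$.*

Thus the time needed to get past $V$ diverges as $h\to0$. We do not prove a rate for this divergence.

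## A.5. Organization of the paper

1. **Semiclassical reduction.** In §B we compute the Heisenberg equation in a simple band to second order. The Berry curvature appears as a drift of size $h$.
2. **Propagation across invariant tori.** In §C we prove Theorem A.2. At times $1/h$ we can only follow observables that the classical flow conserves up to $o(h)$, and a non-integrable flow need not have smooth first integrals besides the energy. The main idea is to quantize the devil's staircase $\theta$, smoothed at a scale $h^\delta$. It is conserved up to $O(h^\infty)$, and its drift averages to a Chern number on each torus.
3. **Arbitrary interfaces.** In §D we prove Theorem A.3 by comparing two projections.
4. **Applications.** In §E we prove Theorems A.1 and A.4.

## A.6. Connections with existing results

Conical edge states have been studied in [BB+23, BBD22, D22, B22, V24, FV26]. It is remarked in [BBD22] that an electric potential prevents the interface from supporting the usual wavepackets, and crossings with varying energy have local normal forms [CV04]. Theorem A.4 is a global statement: the waves do not get through by any route. At fixed $h$, edges are known to carry absolutely continuous spectrum [BW22, DSZ24], and reflectionless states in bent Dirac models [D26]. These works do not give a crossing time such as that of Theorem A.3.

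The drift that we use is the anomalous velocity of solid state physics [SN99]. It was justified in [PST03b, ST13], and the computation in Lemma B.1 follows Stiepan and Teufel [ST13]. On the bounded time intervals covered by their general theorems, the drift moves a wavepacket by $O(h)$, much less than its width. That it averages to a Chern number along a quasi-periodic motion is known in physics, see [MRH17].

The closest mathematical work is by Morin and Rivière [MR24]. They prove quantum unique ergodicity for magnetic Laplacians on the flat torus, under a geometric condition on the field. After exchanging position and momentum as in [POC14], their model is a flat Chern band in a harmonic trap, and the mechanism is the same as ours. Their classical flow is completely integrable, as in the long-time analysis of [AFM15]. In that case they control all eigenfunctions, whereas Corollary A.1 controls almost all of them.

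For scalar non-integrable operators, KAM tori carry very accurate quasimodes [CV77, P00] and typically scars [GH22]. To our knowledge, Theorem A.2 is the first proof of quantum transport through the KAM tori of a non-integrable system.

# B. Semiclassical reduction

## B.1. Quantization

Fix $\delta=1/12$. We write $a\in S_\delta$ if $\partial^\beta a=O(h^{-\delta|\beta|})$ for all $\beta$, and we use the Weyl calculus in this class [Z12, §4]. Operators are uniformly bounded, and
$$a\#b=ab+\frac h{2i}\{a,b\}+\dots,$$
with remainder $O(h^{k(1-2\delta)})$ after $k$ terms. If $a$ is scalar, the terms of even order cancel in $a\#b-b\#a$. When $a$ is periodic in $\xi$, the operator $a^w$ only couples points that differ by an element of $h\mathbb Z^2$. It therefore restricts to the lattice, with the same calculus.

For a scalar function $F$ on $\mathcal U$, define
$$\widehat F=\frac1{(2\pi h)^2}\int_{\mathcal U}F(z)\,|\psi_z\rangle\langle\psi_z|\,dz,\qquad\text{so that}\qquad \langle\widehat FU_\tau\psi_z,U_\tau\psi_z\rangle=\int F(z')\mu_\tau(z,z')\,dz'.$$
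This quantization preserves positivity. The identity $\int|g_z\rangle\langle g_z|\,dz=(2\pi h)^2$ gives
$$\|\widehat F\|\le\|F\|_{L^\infty},\qquad \|\widehat F\|_{\rm tr}\le Ch^{-2}\|F\|_{L^1},\qquad 2\pi h\|\widehat F\|_{\rm HS}\le(1+o(1))\|F\|_{L^2}, \tag{B.1}$$
and, for any operator $A$,
$$\int_{\mathcal U}\|A\psi_z\|^2dz\le(2\pi h)^2\|A\|_{\rm HS}^2. \tag{B.2}$$

Fix a compact set $Q\subset\mathcal U$. The Weyl symbol of $\widehat F$ is $FP$ convolved with a Gaussian of width $\sqrt h$. Hence, for $F\in S_\delta$ supported in $Q$,
$$\widehat F=(FP)^w+o(1),\qquad \widehat F^*\widehat F=\widehat{|F|^2}+o(1),\qquad \widehat F\psi_z=F(z)\psi_z+o(1). \tag{B.3}$$
Remainders are measured in norm, uniformly in $z$.

## B.2. The Heisenberg equation in a simple band

We use the standard adiabatic projector [EW96, PST03a]. There is a compactly supported Hermitian symbol $\Pi$ such that, near $Q$,
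$$\Pi\sim P+hP_1+\dots,\qquad \Pi\#\Pi=\Pi+O(h^\infty),\qquad p\#\Pi=\Pi\#p+O(h^\infty).$$
Its coefficients are built locally from $p$, so only the simplicity of $\lambda$ near $Q$ is needed. For scalar $a\in S_\delta$ supported in $Q$, we set
$$\operatorname{Op}(a)=\Pi^wa^w\Pi^w=\widehat a+o(1).$$

**Lemma B.1.** *There is a smooth real function $M$ near $Q$ such that, for all such $a$,*
$$\frac ih[H,\operatorname{Op}(a)]=\operatorname{Op}\big(X_\lambda a+h\,Wa\big)+O(h^{3/2}),\qquad Wa=\{M,a\}+\Omega(X_\lambda,X_a).$$

*Proof.* 1. We omit the sign $\#$. In a product containing the factor $a$, identities valid near $Q$ can be used at the cost of $O(h^\infty)$.

Near $Q$, the Hermitian symbol $r=\Pi(p-\lambda)\Pi$ is $O(h)$ and satisfies $r=\Pi r\Pi$. Since $P$ has rank one, its leading term is $hMP$ with $M$ real. Iterating, we find a real scalar symbol $\tilde\lambda\sim\lambda+hM+\dots$ such that $\Pi p\Pi=\Pi\tilde\lambda\Pi$ near $Q$.

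2. For any $b,c$ we have $\Pi b\Pi c\Pi=\Pi bc\Pi+\Pi[b,\Pi][c,\Pi]\Pi$. Therefore
$$[p,\Pi a\Pi]=[\Pi\tilde\lambda\Pi,\Pi a\Pi]=\Pi[\tilde\lambda,a]\Pi+\Pi\big[[\tilde\lambda,\Pi],[a,\Pi]\big]\Pi .$$
As $3-6\delta=5/2$, we have $[\tilde\lambda,a]=\frac hi\{\lambda+hM,a\}+O(h^{5/2})$.

The leading terms of $[\tilde\lambda,\Pi]$ and $[a,\Pi]$ are $\frac hiX_\lambda P$ and $\frac hiX_aP$. Up to $O(h^{5/2})$, the double commutator thus contributes the matrix
$$-h^2P[X_\lambda P,X_aP]P=\frac{h^2}{i}\,\Omega(X_\lambda,X_a)P.$$
Multiplying by $i/h$ gives the lemma. ∎

# C. Propagation across invariant tori

## C.1. Setting and main result

We assume $(\mathcal A_1)$ and $(\mathcal A_2)$, and set
$$v(E,y)=\frac{2\pi\nu}{\rho(E,y)}.$$
Let $F_\tau(E,y)$ be an $h$-dependent family of functions, for $\tau$ in a bounded interval. We call it *admissible* if:

- it is supported in a fixed compact subset of $I\times\mathbb S$;
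- $F$, $\partial_EF$, $\partial_yF$ and their first $\tau$-derivatives are bounded in $S_\delta$;
- $\partial_yF$ vanishes when $\operatorname{dist}(y,\mathcal C)\ge h^\delta$.

**Theorem C.1.** *If $F$ is admissible and $r_\sigma=(\partial_\sigma+v\partial_y)F_\sigma$, then in operator norm*
$$U_\tau^*\widehat{F_\tau}U_\tau=\widehat{F_0}+\int_0^\tau U_\sigma^*\,\widehat{r_\sigma}\,U_\sigma\,d\sigma+o(1).$$

## C.2. Averaging on the tori

**Lemma C.1.** *The function $\{\lambda,y\}$ vanishes to infinite order on $y^{-1}(\mathcal C)$. For $y\in\mathcal C$, the invariant probability measure of $\mathcal T_{E,y}$ is $\ell/\rho$, and the mean of $Wy$ for this measure is $v(E,y)$.*

*Proof.* 1. By invariance of the tori, $\{\lambda,y\}=0$ on $y^{-1}(\mathcal C)$. Take $y$ as one of the local coordinates. Since $\mathcal C$ has no isolated points, the first derivatives of a smooth function vanishing on $y^{-1}(\mathcal C)$ also vanish there. The first claim follows by induction.

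2. Let $y\in\mathcal C$. The fields $X_\lambda$ and $X_y$ are independent and tangent to $\mathcal T_{E,y}$. They commute there, because $[X_\lambda,X_y]=X_{\{\lambda,y\}}$.

Moreover $\ell(X_\lambda,X_y)=1$. Indeed, at a given point a linear symplectic map takes $(d\lambda,dy)$ to $(dx_1,dx_2)$, and for these the identity is clear. It follows that both fields preserve $\ell$. In particular, $\ell/\rho$ is the unique invariant probability measure.

3. The term $\{M,y\}=-X_yM$ has mean zero since $X_y$ preserves $\ell$. On the torus we have $\Omega(X_\lambda,X_y)\,\ell=\Omega$, whose integral is $2\pi\nu$. ∎

*Proof of Theorem C.1.* 1. Take $Q=\mathcal U_J$, with $J$ large enough for $Q$ to contain the support of $F$. For $T>0$, let
$$w_T=\frac1T\int_0^T(Wy)\circ e^{tX_\lambda}\,dt,\qquad k_T=\int_0^T\Big(1-\frac tT\Big)(Wy)\circ e^{tX_\lambda}\,dt .$$
Integration by parts gives $X_\lambda k_T=w_T-Wy$.

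On the compact invariant set $K=Q\cap y^{-1}(\mathcal C)$, each ergodic measure is carried by one torus. By Lemma C.1, $Wy-v$ has mean zero for every invariant measure on $K$. Its Birkhoff averages therefore converge to zero uniformly:
$$\sup_K|w_T-v|\to0\qquad\text{as }T\to\infty. \tag{C.1}$$

2. Fix $T$ and introduce the corrected observable
$$b=F+h\big(M\,\partial_EF+k_T\,\partial_yF\big).$$
Let $G$ be one of $F$, $\partial_EF$, $\partial_yF$. Then $X_\lambda G=\{\lambda,y\}\,\partial_yG$. The second factor is supported within $h^\delta$ of $\mathcal C$, and the first is $O(h^\infty)$ there by Lemma C.1. So $X_\lambda G=O(h^\infty)$, with all derivatives.

Since $W$ is a vector field and $W\lambda=-X_\lambda M$, we obtain
$$X_\lambda b+hWb=h\,\partial_EF\,(X_\lambda M+W\lambda)+h\,\partial_yF\,(X_\lambda k_T+Wy)+O(h^{3/2})=h\,w_T\,\partial_yF+O(h^{3/2}).$$

3. Lemma B.1 now gives
$$\frac d{d\sigma}U_\sigma^*\operatorname{Op}(b_\sigma)U_\sigma=U_\sigma^*\operatorname{Op}\big(\partial_\sigma F+w_T\partial_yF\big)U_\sigma+O(h^{1/2}).$$
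We integrate in $\sigma$ and pass from $\operatorname{Op}$ to the positive quantization. By (B.1) and the support property of $\partial_yF$, replacing $w_T$ with $v$ costs at most $C\sup_K|w_T-v|+o(1)$, where $C$ is independent of $T$. Letting $h\to0$ and then $T\to\infty$, we conclude by (C.1). ∎

## C.3. Proof of Theorem A.2

Choose $\beta_h\in S_\delta$ on $\mathbb S$, with values in $[0,1]$, equal to $1$ on $\mathcal C$ and supported within $h^\delta$ of it. Since $\mathcal C$ is closed, $\beta_h\to\mathbf 1_{\mathcal C}$ pointwise.

Define $\gamma_h$ and $\theta_h$ like $\gamma$ and $\theta$, with $\beta_h$ in place of $\mathbf 1_{\mathcal C}$. Then $\gamma_h\ge\gamma$, and $\gamma_h\to\gamma$, $\theta_h\to\theta$ locally uniformly. Every family $G(\tau,E,\theta_h)$, with $G$ smooth and compactly supported in $E\in I$, is admissible. Moreover
$$v\,\partial_y\theta_h=\alpha_h,\qquad \alpha_h:=\frac{\alpha\beta_h}{\gamma_h}.$$
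Below, $\chi$ denotes a function in $C_c^\infty(I,[0,1])$.

*Proof of (i).* 1. Theorem C.1 with $F=\chi(E)$, together with (B.3), gives
$$\int\chi(\lambda(z'))\,\mu_\tau(z,z')\,dz'\to\chi(\lambda(z)).$$
Hence $\mu_\tau(z,\cdot)$ has mass tending to $1$, and it concentrates on the energy surface of $z$.

2. We treat $\nu,\tau\ge0$, the other signs being symmetric. We may assume $\alpha\tau<\gamma$ at $\lambda(z)$, since otherwise the arc is all of $\mathbb S$. Pick $c>\alpha/\gamma$ with $c\tau<1$. Let $g$ be smooth and nondecreasing, zero on $(-\infty,0]$ and positive elsewhere. Define a smooth function on $\mathbb S$ by
$$G_\sigma(\theta(z)+u)=g(u-c\sigma)\,g(1-u),\qquad u\in[0,1],\quad\sigma\in[0,\tau].$$
For every $c'\in[0,c]$,
$$(\partial_\sigma+c'\partial_u)G_\sigma=(c'-c)\,g'(u-c\sigma)\,g(1-u)-c'g(u-c\sigma)\,g'(1-u)\le0 .$$

Take $\chi$ equal to $1$ near $\lambda(z)$, with support so small that $0\le\alpha_h\le c$ on it. For $F_\sigma=\chi\,G_\sigma(\theta_h)$ we then have $r_\sigma\le0$. By Theorem C.1 and positivity,
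$$\int F_\tau(z')\,\mu_\tau(z,z')\,dz'\le F_0(z)+o(1)=o(1).$$
The function $G_\tau$ is positive outside $\theta(z)+[0,c\tau]$. Letting $c$ decrease to $\alpha/\gamma$ proves (i). ∎

*Proof of (ii).* 1. Let $\chi=1$ near $J$ and fix $z\in\mathcal U_J$. Choose $G\in C^\infty(\mathbb S)$ with $G(\theta(z))=0$ and $G'=1$ near the arc in (i). Apply Theorem C.1 to $F=\chi\,G(\theta_h)$, and use (i) at each time between $0$ and $\tau$. This gives
$$\int\Delta(z,z')\,\mu_\tau(z,z')\,dz'=\int_0^\tau\!\!\int(\chi\alpha_h)(z')\,\mu_\sigma(z,z')\,dz'd\sigma+o(1).$$

2. We integrate over $z\in\mathcal U_J$. Since $\mu_\sigma(z,z')=\mu_{-\sigma}(z',z)$, part (i) shows that
$$\int_{\mathcal U_J}\mu_\sigma(z,z')\,dz\to\mathbf 1_J(\lambda(z'))$$
for almost every $z'$. All these quantities are bounded. By dominated convergence, the limit in (ii) is
$$\tau\int_{\mathcal U_J}\frac{\alpha\mathbf 1_{\mathcal C}}{\gamma}\,dz=\tau\int_J\alpha\mathcal V\,dE=2\pi\nu\tau|J|. \qquad ∎$$

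*Proof of (iii).* 1. Let $\chi=1$ near $J$, and set $F_\sigma=\chi\,e^{2\pi i(\theta_h-\alpha\sigma)}$. Then $|r_\sigma|=2\pi\chi|\alpha_h-\alpha|$. The mean of $(\mathbf 1_{\mathcal C}/\gamma-1)^2$ on an energy surface is $(1-\gamma)/\gamma$, so
$$\|r_\sigma\|_{L^2}^2\to4\pi^2\int_{\mathcal U}\chi^2\alpha^2\,\frac{1-\gamma}{\gamma}\,dz .$$

2. By Theorem C.1 and (B.3), uniformly in $z$,
$$\big\|(\widehat{F_\tau}-F_0(z))U_\tau\psi_z\big\|=\|A\psi_z\|+o(1),\qquad A=\int_0^\tau U_\sigma^*\widehat{r_\sigma}U_\sigma\,d\sigma. \tag{C.2}$$
The Hilbert–Schmidt norm is unitarily invariant. Hence (B.1) and (B.2) give
$$\int\|A\psi_z\|^2dz\le\tau^2\sup_\sigma\|r_\sigma\|^2_{L^2}+o(1).$$
This is why we need no information on the dynamics in the gaps.

3. Let $z\in\mathcal U_J$. By (B.3) and (i), the square of the left side of (C.2) equals
$$\int\big|e^{2\pi i\theta(z')}-e^{2\pi i(\theta(z)+\alpha\tau)}\big|^2\mu_\tau(z,z')\,dz'+o(1).$$
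We use $|e^{2\pi i\theta}-e^{2\pi i\theta'}|\ge4\operatorname{dist}(\theta,\theta')$, integrate over $\mathcal U_J$, and let $\chi$ decrease to $\mathbf 1_J$. ∎

## C.4. Eigenfunctions

*Proof of Corollary A.1.* 1. Consider the seminorm
$$\mathcal N(a)=\limsup_{h\to0}\ 2\pi h\Big(\sum_j|\langle\widehat a\phi_j,\phi_j\rangle|^2\Big)^{1/2}.$$
By (B.1), $\mathcal N(a)\le\|a\|_{L^2}$, so its kernel is closed in $L^2(\mathcal U)$.

Suppose that $a_h\to a$ in $L^2$, with supports in a fixed compact set, and that $\sup_j|\langle\widehat{a_h}\phi_j,\phi_j\rangle|\to0$. Then $\mathcal N(a)=0$, because
$$\sum_j|\langle\widehat{a_h}\phi_j,\phi_j\rangle|\le\|\widehat{a_h}\|_{\rm tr}=O(h^{-2}).$$

2. By Lemma B.1, this criterion applies to $X_\lambda b$ for $b\in C_c^\infty(\mathcal U)$. Such functions are dense in the orthogonal complement of the flow-invariant functions. Hence $\mathcal N(a)=0$ if $a$ is carried by the tori of $(\mathcal A_2)$ and has mean zero on each of them.

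3. It remains to treat functions of $(E,y)$. Given $f\in C_c^\infty(I\times\mathbb S)$, let $\bar f_h(E)$ be its mean for the measure $\beta_h\rho\,dy$, and set $a_h=\beta_h(f-\bar f_h)$. The function $F=\int_0^ya_h/v\,dy'$ is periodic in $y$ and admissible.

Theorem C.1 with $\tau=1$, tested on $\phi_j$, gives $\sup_j|\langle\widehat{a_h}\phi_j,\phi_j\rangle|\to0$. So $\mathcal N$ vanishes on $\lim a_h$. These limits are dense among the functions of $(E,y)$ that vanish off $\mathcal C$ and have zero mean at each energy. ∎

# D. Arbitrary interfaces

*Proof of Theorem A.3.* 1. Let $\chi\in C_c^\infty(J,[0,1])$. The operator $\chi(H)$ has a symbol $\chi(p)+O(h)$ that decays rapidly in $x_2$, and also in $\xi$ for Dirac models. This follows from the Helffer–Sjöstrand formula [DS99, §8], upon comparing $H$ with a gapped operator on each side of the interface.

Let $\Lambda_a=\mathbf 1_{x_1>a}$. Let $\Lambda$ be a smooth step that agrees with it for $|x_1-a|\ge\eta$. The usual trace estimates [DS99, §9] give
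$$\|[\chi(H),\Lambda]\|_{\rm tr}=O_\eta(h^{-1}),\qquad \|\chi(H)(\Lambda-\Lambda_a)\|_{\rm tr}\le(C\eta+o(1))h^{-2}.$$
Since $\eta$ is arbitrary,
$$\|[\chi(H),\Lambda_a]\|_{\rm tr}=o(h^{-2}). \tag{D.1}$$
The same holds with $\chi^2$ in place of $\chi$, and with $b$ in place of $a$.

2. Set
$$Z=\chi(H)^2,\qquad L_1=U_\tau^*\Lambda_bU_\tau,\qquad L_2=\Lambda_a,\qquad A=L_1-L_2 .$$
We look for a state on which $A$ is close to $1$.

For a smooth step $\Lambda$, integrating (A.3) in time gives
$$\operatorname{Tr}Z(U_\tau^*\Lambda U_\tau-\Lambda)=\frac{\nu\tau}{2\pi h^2}\int\chi^2 .$$
Replacing $\Lambda$ with $\Lambda_b$ does not change this trace, since $Z(\Lambda-\Lambda_b)$ is trace-class and $Z$ commutes with $U_\tau$. Therefore $ZA$ is trace-class, and
$$h^2\operatorname{Tr}(ZA)\to c:=\frac{\nu\tau}{2\pi}\int\chi^2-\frac1{4\pi^2}\int_{a<x_1<b}\operatorname{tr}\chi(p)^2\,dx\,d\xi .$$
As $\tau>\mathcal V/(2\pi\nu)$, we can fix $\chi$ close enough to $\mathbf 1_J$ that $c>0$.

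3. We use the algebra of two projections [ASS94]. The operator $B=1-L_1-L_2$ satisfies $AB=-BA$ and $B^2=1-A^2$, and $A^2$ commutes with $L_1$ and $L_2$.

Fix $\varepsilon\in(0,1)$ and let $Q_\pm=\mathbf 1(\pm A>1-\varepsilon)$. We can write
$$Q_+-Q_--A=\varphi(A)B^2,$$
where $\varphi$ is odd and $\varphi(s)/s$ is bounded. Cyclicity of the trace and anticommutation give
$$\operatorname{Tr}\big(Z\varphi(A)B^2\big)=-\operatorname{Tr}\big(Z\varphi(A)B^2\big)+\operatorname{Tr}\big([B,Z]\varphi(A)B\big).$$
The last term is $o(h^{-2})$ by (D.1). It follows that
$$\|\chi(H)Q_+\|_{\rm HS}^2-\|\chi(H)Q_-\|_{\rm HS}^2=(c+o(1))h^{-2}. \tag{D.2}$$

4. Let $L$ be $L_2$ or $1-L_1$. These two projections add up to $1-A$, so $\|LQ_+\|^2\le\varepsilon$. They also commute with $Q_++Q_-$. Using (D.1) and then (D.2),
$$\|L\chi(H)Q_+\|_{\rm HS}\le\sqrt\varepsilon\,\|\chi(H)(Q_++Q_-)\|_{\rm HS}+o(h^{-1})\le\big(\sqrt{2\varepsilon}+o(1)\big)\|\chi(H)Q_+\|_{\rm HS}.$$
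Expand these norms in an orthonormal basis of the range of $Q_+$. For small $h$, one basis vector has an image $\Psi_0\neq0$ under $\chi(H)$ such that
$$\|L_2\Psi_0\|^2+\|(1-L_1)\Psi_0\|^2\le5\varepsilon\|\Psi_0\|^2 .$$
Letting $\varepsilon\to0$ slowly with $h$ produces the required solutions.

5. We turn to optimality. Let $P(\xi)$ be a rank-one projector on $\mathbb T^2$ with Chern number $\pm\nu$, and let the $x_2$-axis have irrational slope relative to the lattice. Take
$$p=V(x_2)P+2(1-P),$$
where $V$ is nondecreasing, $V(x_2)=x_2$ for $|x_2|\le1/2$, and $V=\pm1$ near $\pm\infty$. For the appropriate sign, this interface has index $\nu$ in $I=(-1/2,1/2)$, and $\mathcal V=4\pi^2(b-a)$.

With $\lambda=V(x_2)$ and $y=x_1\in\mathbb R$, all the tori are invariant and uniquely ergodic, and $|v|=\nu/2\pi$. The proofs of Lemma B.1 and Theorem C.1 apply with $\mathcal C=\mathbb R$. Indeed, compactness in $y$ only served to make the estimates uniform, and here $p$ does not depend on $y$.

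Apply Theorem C.1 to $\chi(E)G(y-v\tau)$, with $G\in C_b^\infty(\mathbb R)$ and $\chi=1$ on $J$. Since $\widehat{\chi G}=G(x_1)\chi(H)+o(1)$, every normalized $\Psi_0$ with spectrum in $J$ satisfies
$$G(x_1-v\tau)\,U_\tau\Psi_0=U_\tau\,G(x_1)\Psi_0+o(1).$$
So no solution crosses before $\tau=(b-a)/|v|=\mathcal V/(2\pi\nu)$. ∎

# E. Applications to topological insulators

## E.1. Chern insulators in a trap

We use the following form of the KAM theorem.

**Theorem E.1** (Pöschel [P82]). *Let $K_0$ be real-analytic near a closed ball $B\subset\mathbb R^2$ on which $\nabla K_0$ is a diffeomorphism. For small $\kappa>0$, let $D_\kappa$ be the set of $\omega\in\nabla K_0(B)$, at distance at least $\kappa$ from the boundary, such that $|\omega\cdot n|\ge\kappa|n|^{-2}$ for all $n\in\mathbb Z^2\setminus0$.*

*If $K\in C^\infty(B\times\mathbb T^2)$ is close enough to $K_0$, there is a smooth map $\omega_K:B\times\mathbb T^2\to\mathbb R^2$ whose level sets above $D_\kappa$ are invariant tori of $X_K$, each carrying a flow conjugate to an irrational linear flow. Moreover $\omega_K\to\nabla K_0$ in $C^1$ as $K\to K_0$ in $C^\infty$.*

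*Proof of Theorem A.1.* 1. Fix a bounded open interval $I\supset J$ and a small $\eta>0$. The shell $\mathcal U=\{x\text{ near }\Gamma,\ \lambda\in I\}$ lies within $O(1/R)$ of $\Gamma\times\mathbb T^2$. Let $T_\Gamma$ be the period of the flow of $\nabla V^\perp$ on $\Gamma$. We parametrize $\Gamma$ by $y_0\in\mathbb S$, with $\nabla V^\perp\cdot\nabla y_0=1/T_\Gamma$.

On $\Gamma$ we have
$$\det\nabla^2(V+kV^2)=\det\nabla^2V+2k\,\langle\nabla^2V\,\nabla V^\perp,\nabla V^\perp\rangle .$$
The last bracket vanishes only where the curvature of $\Gamma$ does. By analyticity, this happens at finitely many points.

We can therefore cover all of $\Gamma$, except for a set of $y_0$-measure $\eta$, by finitely many disjoint closed arcs with the following property. Each lies inside a ball $B$ such that the curvature does not vanish on $\Gamma\cap B$, and Theorem E.1 applies on $B$ to $K_0=V+kV^2$, with $k=0$ or $1$.

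We apply it to $K=\lambda/R+k(\lambda/R)^2$, which tends to $K_0$ as $R\to\infty$. On each energy surface in $\mathcal U$, the field $X_K$ is a nonzero constant multiple of $X_\lambda$.

2. Near each arc, the direction of $\nabla V$ is a coordinate on $\Gamma$, so that $y_0=g(\arg\nabla V)$ for a local diffeomorphism $g$. Define $y=g(\arg\omega_K)$ near the arcs. Using a partition of unity in $x$, glue these functions with any smooth extension of $y_0$.

As $R\to\infty$, the pair $(\lambda/R,y)$ converges in $C^1$ to a system of coordinates near $\Gamma$, independent of $\xi$. Hence $(\lambda,y,\xi)$ is a diffeomorphism from $\mathcal U$ onto $I\times\mathbb S\times\mathbb T^2$ for large $R$. This proves $(\mathcal A_1)$.

Let $\mathcal C$ be the set of values of $y_0$ at the points of the arcs where $|\nabla V\cdot n|\ge2\kappa|n|^{-2}$ for all $n\ne0$. For small $\kappa$ its measure exceeds $1-2\eta$. After removing a countable set, it is compact without isolated points.

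Let $R$ be large and $y\in\mathcal C$. At any point of $\mathcal T_{E,y}$, the vector $\omega_K$ is a multiple, close to $1$, of one of these gradients. So it belongs to $D_\kappa$, and the point lies on a KAM torus. Both $\lambda$ and $y$ are constant on this torus, which must then be $\mathcal T_{E,y}$. This proves $(\mathcal A_2)$.

3. The tori are graphs over $\mathbb T^2$. They are oriented by $d\xi_1\wedge d\xi_2$, because $dV\wedge dy_0=T_\Gamma^{-1}dx_1\wedge dx_2$ on $\Gamma$. Thus the two definitions of $\nu$ agree. As $R\to\infty$,
$$R\rho\to4\pi^2T_\Gamma,\qquad \frac\alpha R\to\frac\nu{2\pi T_\Gamma}.$$
For large $R$ we deduce that $\gamma\ge1-3\eta$ and $\operatorname{dist}(\theta,y)\le3\eta$.

Take $\tau=s/R$. Then $\alpha\tau$ tends to $\nu s/(2\pi T_\Gamma)$, which is the increment of $y_0$ along (A.2).

4. The function $\theta$ determines $x$ up to $O(\eta)$ and is classically conserved. This gives (i).

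The full phase space density $(2\pi h)^{-2}|\langle g_{z'},\Psi_t\rangle|^2$ dominates $\mu_\tau(z,z')$, and both have mass tending to $1$. Its position marginal is $|\Psi_t|^2$ convolved with a Gaussian of width $\sqrt h$. Hence (ii) follows from Theorem A.2(i), once $\eta$ is small.

The right side of Theorem A.2(iii) is $O(\eta)\,|\mathcal U_J|$. Chebyshev's inequality gives (iii).

Finally, we only used that $\lambda/R$ is close to $V$ and that the eigenbundle has Chern number $\nu$. Both properties survive small perturbations of $p$. ∎

## E.2. Domain wall Dirac operators with a potential

The symbol (A.4) is singular on
$$\Sigma=q^{-1}(0),\qquad q=|\xi|^2+m^2-V^2 .$$
The projection $\{|m|\le|V|\}$ of $\Sigma$ lies close to $\Gamma$. On $\Sigma$, let $s$ be the arclength coordinate of the nearest point of $\Gamma$, increasing from $\Gamma_-$ to $\Gamma_+$.

Since $V$ is small in $C^1$, both $m-V$ and $m+V$ are increasing along the normals to $\Gamma$. So $\{|m|\le|V|\}$ meets each normal in an interval. This interval reduces to a point exactly when $V$ vanishes at the foot of the normal. Otherwise $V$ keeps a strict sign on it.

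Let $a,b\in\Gamma$ be consecutive simple zeros of $V|_\Gamma$, with $s_a<s_b$. We assume that $V>0$ between them, the other case being identical with the other eigenvalue. The compact set
$$\Sigma_0=\Sigma\cap\{s_a\le s\le s_b\}$$
is attached to the rest of $\Sigma$ only at $z_a=(a,0)$ and $z_b=(b,0)$. Away from these two points, it is a regular level set of the simple eigenvalue $\lambda=V-\sqrt{|\xi|^2+m^2}$. There, the field $X_\lambda=-X_q/(2V)$ is bounded.

We call *connection* a trajectory of $X_q$ in $\Sigma_0$ going from $z_a$ to $z_b$. The map $\xi\mapsto-\xi$ reverses time, so a trajectory from $z_b$ to $z_a$ also yields a connection.

**Lemma E.1.** *Near any element of $\mathcal O$, the potentials that have a connection form a meager set.*

*Proof.* 1. The vectors $\nabla m(a)$ and $\nabla V(a)$ are independent. Hence $m^2-V^2$ has a nondegenerate saddle at $a$, and $z_a$ is a saddle-center equilibrium of $X_q$.

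On its center manifold, $q$ has a strict minimum at $z_a$. The trajectories leaving $z_a$ therefore lie on its one-dimensional unstable manifold; see [C68]. Since $V$ changes sign along this curve, exactly one of its two branches enters $\Sigma_0$. We call it $\zeta^-_V$. Likewise, exactly one trajectory $\zeta_V^+$ in $\Sigma_0$ ends at $z_b$.

We place $\zeta_V^-(0)$ and $\zeta_V^+(0)$ on the local invariant manifolds, at a fixed small distance from $z_a$ and $z_b$. These points depend continuously on $V$. The potentials with a connection thus form the union of the closed sets
$$\mathcal B_n=\{V:\ \zeta^+_V(0)\in\zeta^-_V([0,n])\},\qquad n\in\mathbb N.$$
We show that each has empty interior.

2. Let $V\in\mathcal B_n$. Write $\zeta_V^-(t)=(x(t),\xi(t))$ and $\zeta^+_V(0)=\zeta_V^-(t_1)$.

The connection has distinct ends, so it is neither periodic nor symmetric under time reversal. Hence $\xi(t)\ne0$ for all $t$. For the same reason, if $x(t)=x(t')$ with $t\ne t'$, then $\xi(t)\ne\pm\xi(t')$. These two vectors have the same length, so all self-intersections of the curve $x(t)$ are transverse, and there are at most countably many.

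Choose $t_0\in(0,t_1)$ such that $x(t_0)$ is visited only once.

3. Let $w$ be a smooth function supported near $x(t_0)$ and vanishing on the curve, with $\nabla w(x(t))=\varphi(t)\mathbf n(t)$. Here $\mathbf n$ is the unit normal, and $\varphi$ is an approximation of the Dirac mass at $t_0$.

Replace $V$ with $V-\epsilon w/(2V)$. This adds $\epsilon w+O(\epsilon^2)$ to $q$ and leaves $\zeta^\pm_V(0)$ unchanged. The first variation of $\zeta_V^-(t_1)$ is close to the image of $(0,-\mathbf n(t_0))$ under the linearized flow from $t_0$ to $t_1$. This image is not parallel to $X_q$, because $X_q$ has a nonzero position component at time $t_0$.

Since $\zeta_V^-$ is injective on $[0,n]$, the perturbed trajectory could only reach $\zeta^+_V(0)$ at a time tending to $t_1$ as $\epsilon\to0$. This would force the first variation to be parallel to $X_q$. So the perturbed potential is outside $\mathcal B_n$ for small $\epsilon\neq0$. ∎

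**Lemma E.2.** *Suppose that there is no connection, and let $T>0$. There is a smooth function $f:\Sigma_0\to[0,1]$, equal to $0$ near $z_a$ and to $1$ near $z_b$, such that $|X_\lambda f|\le1/T$.*

*Proof.* 1. There are closed neighborhoods $N_a,N_b$ of $z_a,z_b$ in $\Sigma_0$ that are not joined by any trajectory of $X_\lambda$ of duration at most $T$. Otherwise, since $X_\lambda$ is bounded, the Arzelà–Ascoli theorem would give a path between $z_a$ and $z_b$ that follows $X_\lambda$ away from these points. Part of this path would yield a connection.

2. Let $X=\beta X_\lambda$, where $0\le\beta\le1$ vanishes near $z_a,z_b$ and equals $1$ outside $N_a\cup N_b$. The sets swept by $N_a$ and $N_b$ under the flow of $X$ during $[0,T]$ are compact and disjoint.

Take a smooth function $f_0$ with values in $[0,1]$, equal to $0$ on the first set and to $1$ on the second. Set
$$f=\frac1T\int_0^Tf_0\circ e^{tX}\,dt .$$
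Then $f=0$ on $N_a$, $f=1$ on $N_b$, and $|Xf|\le1/T$. Outside $N_a\cup N_b$ we have $X=X_\lambda$, which gives the bound. ∎

*Proof of Theorem A.4.* 1. By Lemma E.1 and separability, the potentials having a pair $a,b$ without connection form a residual subset of $\mathcal O$. Fix such a $V$ and a time $t$, and normalize $\Psi_0$.

Since $p(x_0,0)=0$, we have $\|H\Psi_{t'}\|=\|H\Psi_0\|=O(\sqrt h)$ for all $t'$. Let $\mathfrak m$ be a matrix-valued semiclassical measure [Z12, §5] of any sequence $\Psi_{t_h}$ with $|t_h|\le|t|$. Then $p\,\mathfrak m=0$.

By finite speed of propagation, and because $hD\Psi_{t_h}$ is bounded in $L^2$, the trace of $\mathfrak m$ is a probability measure on the compact set $\Sigma\cap\{|x-x_0|\le|t|\}$. On $\Sigma_0\setminus\{z_a,z_b\}$, we have $\mathfrak m=P\operatorname{tr}\mathfrak m$, where $P$ is the eigenprojector of $\lambda$.

2. Take $f$ from Lemma E.2. Extend it smoothly to $\mathbb R^4$, so that it equals $0$ near $\Sigma\cap\{s\le s_a\}$ and $1$ near $\Sigma\cap\{s\ge s_b\}$. Then cut it off outside a neighborhood of the above compact set. We have
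$$\frac d{dt'}\langle f^w\Psi_{t'},\Psi_{t'}\rangle=\langle\{p,f\}^w\Psi_{t'},\Psi_{t'}\rangle+O(h).$$
Since $P\,dp\,P=d\lambda\,P$, the limit points of the right side have the form $\int X_\lambda f\,d(\operatorname{tr}\mathfrak m)$. They are bounded by $1/T$.

As $f(x_0,0)=0$, it follows that
$$\limsup_{h\to0}\,\langle f^w\Psi_t,\Psi_t\rangle\le\frac{|t|}T .$$
On $\Sigma$ we have $f\ge0$, and $f=1$ above the part of $\Gamma_+$ within reach of the solution. Any weak limit of $|\Psi_t|^2dx$ therefore gives $\Gamma_+$ a mass at most $|t|/T$. Since $T$ is arbitrary, this mass is zero. ∎
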